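\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Quasi-positive curvature on products of arbitrarily many spheres}
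\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of $N$ copies of $S^n$ admits a metric with quasi-positive curvature whenever $n\geq 9N^2$. Thus compact symmetric spaces of every rank admit such metrics, and $\Z_2^N$ is the fundamental group of a closed quasi-positively curved manifold for every $N$. The construction starts from a nonnegatively curved left-invariant metric on $SO(n+1)^N$ whose dual is a Hamiltonian of the Gaudin model. A plane has zero curvature for that metric exactly when two rational Lax matrices commute.
\end{abstract}

\maketitle

\section{Introduction}

Closed manifolds with positive sectional curvature are hard to find; see~\cite{Z1} for the classical examples. The generalized Hopf conjecture predicted that no compact symmetric space of rank greater than one is among them. Recent preprints contradict this in rank two. Brendle and Hung construct positive curvature on $S^2\times S^2$~\cite{BH}, and Guo, Fang and Lu do so on $S^2\times S^3$ and $S^3\times S^3$~\cite{GFL1,GFL2}; see also~\cite{PS}.

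Nonnegative curvature, on the other hand, exists on every compact homogeneous space. A nonnegatively curved metric has \emph{quasi-positive curvature} if all planes at some point are positively curved, and \emph{almost-positive curvature} if this holds on an open dense set of points. Since the exotic sphere of Gromoll and Meyer~\cite{GM}, examples have been found by Petersen and Wilhelm~\cite{PW}, Wilking~\cite{W}, Tapp~\cite{T1}, Kerin~\cite{K}, Kerr and Tapp~\cite{KT}, and others. The purpose of this search is to learn how much of the variety of nonnegative curvature survives when one asks for a point of positive curvature.

The known examples have unbounded dimension, but their topology stays close to that of a bundle whose base and fiber have rank one. In particular, we know of no symmetric space of rank greater than two that has been shown in the literature to admit quasi-positive curvature. The goal of this paper is to show that there is no bound on the rank.

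\begin{theorem}\label{T:main}
Let $N\geq 2$ and $n\geq 9N^2$. The product $S^n\times\cdots\times S^n$ of $N$ spheres admits a metric with quasi-positive curvature. For this metric, the antipodal map of each factor is an isometry, and the projection onto each subproduct is a Riemannian submersion.
\end{theorem}

\begin{cor}\label{C:main}
\
\begin{enumerate}
\item For every $N$, there is a simply connected compact symmetric space of rank $N$ that admits a metric with quasi-positive curvature.
\item For every $N$, the group $\Z_2^N$ is the fundamental group of a closed manifold with quasi-positive curvature.
\item The total Betti number of a closed simply connected manifold with quasi-positive curvature is not bounded by any polynomial in the dimension.
\end{enumerate}
\end{cor}

For (2), take the quotient $(\RP^n)^N$. For (3), note that $(S^{9N^2})^N$ has dimension $9N^3$ and total Betti number $2^N$. Part (2) bears on Chern's question whether abelian fundamental groups in positive curvature are cyclic. The counterexamples of~\cite{Sh,GS} have rank two, and we see that in quasi-positive curvature the rank is unbounded.

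The main ingredient is the following family of metrics.

\begin{definition}\label{D:gaudin}
Let $G$ be a compact Lie group with bi-invariant metric $Q$. Let $z_a$, $a\in\cA$, be finitely many distinct real numbers, and let $f$ be a real polynomial. Put
$$c_{ab}=\frac{f(z_a)-f(z_b)}{z_a-z_b}\quad(a\neq b),\qquad c_{aa}=f'(z_a),$$
and suppose that $C=(c_{ab})$ is positive definite. Let $C$ act on $\mg^\cA$ by $(CX)_a=\sum_b c_{ab}X_b$. The left-invariant metric $Q(C^{-1}\cdot,\cdot)$ on $G^\cA$ is called a \emph{Gaudin metric}. We call $X\in\mg^\cA$ the \emph{momentum} of the vector $CX$, and we call
$$L_X(z)=\sum_{a\in\cA}\frac{X_a}{z-z_a}$$
its \emph{Lax matrix}.
\end{definition}

The dual metric $Q(X,CX)$ is a Hamiltonian of Gaudin's integrable spin chain~\cite{Ga}. For suitable $z_a$ and $f$, the curvature is nonnegative, and it vanishes exactly when $[L_X(z),L_Y(z)]=0$ for all $z$. The rest of the proof studies commuting Lax matrices whose residues have rank two. It produces points of positive curvature near one particular configuration. We do not know whether our metric has almost-positive curvature, and we have not optimized the bound $9N^2$.

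In Section 2, we recall earlier examples and explain why the usual deformation is not enough. In Section 3, we compute the curvature of Gaudin metrics and define the metric of Theorem~\ref{T:main}. Section 4 collects some linear algebra, and Section 5 finds a point of positive curvature.

\section{Previously known examples of quasi-positive curvature}

Wilking~\cite{W} found almost-positive curvature on the projective tangent bundles of projective spaces. Their universal covers include $S^2\times S^3$ and $S^6\times S^7$. Tapp~\cite{T1} gave a condition on a triple $H\subset K\subset G$ under which $G/H$ has quasi-positive curvature, and Kerr and Tapp~\cite{KT} classified the triples that satisfy it. The base $G/K$ and the fiber $K/H$ of such a triple are positively curved. One of their new examples, $G_2/U(2)$, is the Grassmannian of oriented $2$-planes in $\R^7$, which has rank two. DeVito and Nance~\cite{DN} later gave it almost-positive curvature. More recent examples include generalized Eschenburg spaces~\cite{DW} and finite quotients of the Wallach spaces~\cite{GL}.

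These constructions rest on Cheeger deformations~\cite{Ch,Z2}, which we also need. Suppose that a compact group $K$ acts isometrically on a nonnegatively curved manifold $(M,g)$. Let $\mu:T^*M\to\mathfrak{k}$ be the moment map, defined using a bi-invariant metric on $K$. The deformed metric $g'$ is the one for which $M\times K\to M$, $(p,\gamma)\mapsto\gamma^{-1}p$, is a Riemannian submersion. A covector $X$ pulls back to $(X,-\mu(X))$, so the dual metric increases by $|\mu(X)|^2$. We say that two covectors span a zero-curvature plane if their metric duals do. O'Neill's formula gives:

\begin{lem}\label{L:cheeger}
The metric $g'$ has nonnegative curvature. It is invariant under $K$ and under every isometry of $g$ that commutes with $K$. If the covectors $X,Y$ span a zero-curvature plane for $g'$, then they do so for $g$, and $[\mu(X),\mu(Y)]=0$.
\end{lem}

A covector with zero moment passes this test against every other covector. For example, on a product of three round spheres, let $X$ be the differential of $\lb p_1,p_2\rb$ and let $Y$ be supported on the third factor. By~\cite{T2}, their plane keeps zero curvature under all deformations along the diagonal orthogonal group and its subgroups. A Gaudin metric sees more. The diagonal moment $\sum X_a$ is only the first coefficient in the expansion of $L_X$ at infinity.

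\section{New metrics with nonnegative curvature}

Fix a Gaudin metric. For $X,Y\in\mg^\cA$, let $\kappa(X,Y)$ be the unnormalized sectional curvature of the vectors $CX,CY$, and put $\cZ=[L_X,L_Y]$. We write $\Res$ for the sum of the residues at the points $z_a$.

\begin{prop}\label{P:formula}
We have
$$\kappa(X,Y)=-\frac12\Res_z\Res_w\frac{(f(z)-f(w))^3}{z-w}\,Q(\cZ(z),\cZ(w))-\frac34\,Q(D,C^{-1}D),$$
where
$$D_a=\Res_w\frac{(f(z_a)-f(w))^2}{z_a-w}\,\cZ(w).$$
\end{prop}

\begin{proof}
Put $x=CX$, $y=CY$, $A=[X,y]+[x,Y]$ and $S=[x,Y]-[X,y]$. P\"uttmann's formula for a left-invariant metric~\cite{P} (see also~\cite{HT}) reads
$$\kappa=\tfrac12Q(A,[x,y])-\tfrac34Q([x,y],C^{-1}[x,y])+\tfrac14Q(S,CS)-Q([x,X],C[y,Y]).$$
Define $D=[x,y]-CA$; we will see that this agrees with the statement. Then
\begin{equation}\label{E:putt}
\kappa+\tfrac34Q(D,C^{-1}D)=-\tfrac14Q(A,CA)-Q(A,D)+\tfrac14Q(S,CS)-Q([x,X],C[y,Y]).
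\end{equation}

We use the splitting familiar from the theory of $r$-matrices~\cite{Se}. A $\mg$-valued rational function with poles among the $z_a$ decomposes as $u=u_++u_-$, where $u_+$ is a polynomial and $u_-$ vanishes at infinity. The pairing $(u,v)=\Res Q(u,v)$ satisfies $(u_+,v_+)=(u_-,v_-)=0$. Say that a polynomial $\zeta$ \emph{represents} $x\in\mg^\cA$ if $\zeta(z_a)=x_a$ for all $a$. In that case $(\zeta,L_Y)=Q(x,Y)$ and $[\zeta,L_Y]_-=L_{[x,Y]}$. The polynomial $(fL_X)_+$ represents $CX$, so $Q(CX,Y)=(fL_X,L_Y)$. These facts hold for arbitrary elements of $\mg^\cA$.

Let $u=L_X$, $v=L_Y$, $\hat u=(fu)_-$ and $\hat v=(fv)_-$. Thus $fu-\hat u$ and $fv-\hat v$ represent $x$ and $y$. Put
$$U_1=(f\cZ)_+,\qquad U_2=(f^2\cZ)_+,\qquad T=(f\cZ)_-,\qquad E=[u,\hat v]+[\hat u,v].$$
Then
$$L_A=2T-E,\quad L_S=[u,\hat v]-[\hat u,v],\quad L_{[x,X]}=[u,\hat u],\quad L_{[y,Y]}=[v,\hat v].$$
The function $[fu-\hat u,fv-\hat v]=f^2\cZ-fE+[\hat u,\hat v]$ is a polynomial. Hence $[x,y]$ is represented by $U_2-(fE)_+$, and $[\hat u,\hat v]=(fE-f^2\cZ)_-$. Since $(fT)_+=U_2-fU_1$, the vector $CA$ is represented by $2(U_2-fU_1)-(fE)_+$. So $D$ is represented by $2fU_1-U_2$.

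The Jacobi identity gives
$$Q([u,\hat u],[v,\hat v])=Q(\cZ,[\hat u,\hat v])-Q([u,\hat v],[\hat u,v]).$$
The last two terms of~\eqref{E:putt} therefore add up to
$$\tfrac14(fE,E)-(f\cZ,[\hat u,\hat v])=\tfrac14(fE,E)-(U_1,fE-f^2\cZ),$$
and the right side of~\eqref{E:putt} equals
$$(fT,E-T)-(2T-E,\,2fU_1-U_2)-(U_1,fE-f^2\cZ).$$
In the first pairing we may replace $fT$ by $U_2-fU_1$. The terms containing $E$ then cancel. Now $T$ is paired only with polynomials, so it may be replaced by $f\cZ$. What remains is $(U_2,f\cZ)-2(U_1,f^2\cZ)$. Finally,
$$U_j(z)=\Res_w\frac{f(z)^j-f(w)^j}{z-w}\,\cZ(w).$$
This gives the stated formula for $D$, and shows that the right side of~\eqref{E:putt} is
$$-\Res_z\Res_w\frac{f(z)(f(z)-f(w))^2}{z-w}\,Q(\cZ(z),\cZ(w)).$$
Symmetrizing in $z$ and $w$ completes the proof.
\end{proof}

Huizenga and Tapp~\cite{HT} observed that, when the inverse of a bi-invariant metric is perturbed linearly, the curvature of a commuting pair first changes at third order. The next result makes that order positive.

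\begin{cor}\label{C:nonneg}
Let $g_a$, $a\in\cA$, be real numbers such that the quadratic form
$$q(r)=-\frac12\sum_{a\neq b}\frac{(g_a-g_b)^3}{z_a-z_b}\,r_ar_b$$
is positive definite on the hyperplane $\sum r_a=0$. Choose $f$ with $f(z_a)=tg_a$ and $f'(z_a)=1$. For all small $t>0$, the Gaudin metric has nonnegative curvature, and $\kappa(X,Y)=0$ if and only if $[L_X,L_Y]\equiv0$.
\end{cor}

\begin{proof}
Write $\cZ=\sum_a\big(Z_a(z-z_a)^{-2}+R_a(z-z_a)^{-1}\big)$. Since $\cZ=O(z^{-2})$, we have $\sum R_a=0$. Consider the polynomial $(f(z)-f(w))^3/(z-w)$. At $(z_a,z_a)$, it vanishes together with its first derivatives, and its mixed second derivative is $-2$. At $(z_a,z_b)$ with $a\neq b$, its value is $t^3(g_a-g_b)^3/(z_a-z_b)$, its first derivatives are $O(t^2)$, and its mixed derivative is $O(t)$. Similarly, $|D+Z|\leq O(t)|Z|+O(t^2)|R|$, and $C=I+O(t)$. Hence, for a constant $c>0$,
$$\kappa\geq\big(\tfrac14-O(t)\big)|Z|^2-O(t^2)|Z||R|+\big(ct^3-O(t^4)\big)|R|^2.$$
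Since $2t^2|Z||R|\leq t^{1/2}|Z|^2+t^{7/2}|R|^2$, this is at least $\frac18|Z|^2+\frac c2t^3|R|^2$ for small $t$. Conversely, $\cZ\equiv0$ gives $\kappa=0$ by Proposition~\ref{P:formula}.
\end{proof}

From now on, $\cA=\{\pm1,\dots,\pm N\}$.

\begin{lem}\label{L:numbers}
For large $T$, the numbers $z_{\pm a}=\pm(T^2+a^2)$ and $g_{\pm a}=\pm(T+a)$, $1\leq a\leq N$, satisfy the hypothesis of Corollary~\ref{C:nonneg}.
\end{lem}

\begin{proof}
Let $a,b>0$. For the pairs $(a,b)$ and $(-a,-b)$, the fraction in $q$ equals $a+b-4ab/(a+b)$, an expression which vanishes when $a=b$. For the pair $(a,-b)$, it equals $4T+6(a+b)+O(1/T)$. With $s=\sum_{a>0}r_a=-\sum_{a>0}r_{-a}$, we get
$$q(r)=2\sum_{a,b>0}\frac{ab}{a+b}(r_ar_b+r_{-a}r_{-b})+4Ts^2+O(|s||r|)+O(|r|^2/T),$$
with constants independent of $T$. The Cauchy matrix $(1/(a+b))$ is positive definite, and the claim follows.
\end{proof}

We now define the metric on $M=(S^n)^N$. Put $l=4N^2+1$ and $k=n+1-l$, so that
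\begin{equation}\label{E:dims}
k-l>N(N-1),\qquad l-2N>2N(2N-1).
\end{equation}
Write $V=\R^{n+1}=V_+\oplus V_-$ with $V_+=\R^k$ and $V_-=\R^l$. Let $J$ act as $\pm1$ on $V_\pm$, and let $v^\pm$ denote the components of a vector $v$. We write $x\wedge p=xp^T-px^T$, and we write $A^{(j)}$ for the upper left $j\times j$ block of a matrix $A$.

Let $G=SO(n+1)$, and give $G^\cA$ a metric from Corollary~\ref{C:nonneg} and Lemma~\ref{L:numbers}. Since $c_{-a,-b}=c_{ab}$, the automorphism $(\gamma_a)\mapsto(J\gamma_{-a}J)$ is an isometry. Its fixed group is totally geodesic. This group is isomorphic to $G^N$, and its momenta are those with $X_{-a}=JX_aJ$. (The same reflection appears in the Gaudin model with boundary~\cite{Hi}.)

Let $g_0$ be the quotient metric on $M=SO(n)^N\backslash G^N$. Here the coset of $(\gamma_a)$ is the point $p=(p_1,\dots,p_N)$ with $p_a=\gamma_a^{-1}e$, where $e$ is a unit vector fixed by $SO(n)$. Put $p_{-a}=Jp_a$. The momenta of the horizontal vectors over $p$ form the space
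$$\mm_p=\{X\mid X_a=x_a\wedge p_a,\ x_a\in V,\ x_{-a}=Jx_a\},$$
which is naturally the cotangent space $T_p^*M$.

The diagonal right action of $K=SO(k)\times SO(l)$ is isometric. Up to a constant factor, the moment of $X$ is $(\alpha_X,\delta_X)$, where
$$\alpha_X=\sum_{a>0}x_a^+\wedge p_a^+,\qquad\delta_X=\sum_{a>0}x_a^-\wedge p_a^-.$$
Let $g$ be obtained from $g_0$ by successive Cheeger deformations along the standard chain
\begin{multline*}
SO(k)\times SO(l)\supset SO(k-1)\times SO(l)\supset\cdots\supset SO(l)\times SO(l)\\
\supset\Delta SO(l)\supset\Delta SO(l-1)\supset\cdots\supset\Delta SO(2N).
\end{multline*}
By O'Neill's formula, Corollary~\ref{C:nonneg} and Lemma~\ref{L:cheeger}, the metric $g$ has nonnegative curvature, and each of its zero-curvature planes is spanned by a flat pair in the following sense.

\begin{definition}
A \emph{flat pair} at $p$ consists of linearly independent $X,Y\in\mm_p$ such that:
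\begin{enumerate}
\item[(F1)] $[L_X(z),L_Y(z)]=0$ for all $z$;
\item[(F2)] $[\alpha_X^{(j)},\alpha_Y^{(j)}]=0$ for $l\leq j\leq k$;
\item[(F3)] $[\alpha_X^{(j)}+\delta_X^{(j)},\alpha_Y^{(j)}+\delta_Y^{(j)}]=0$ for $2N\leq j\leq l$.
\end{enumerate}
\end{definition}

The double poles in (F1) give $[X_a,Y_a]=0$, so $X_a$ and $Y_a$ are linearly dependent for each $a$.

The antipodal maps of the factors are induced by left translations and commute with $K$, so they are isometries of $g$. The dual metric of $g$ is a quadratic form in $(X_a)$ whose coefficients do not depend on $p$. Hence the length of a covector pulled back from a subproduct is constant along the fibers, and the projection is a Riemannian submersion. To prove Theorem~\ref{T:main}, it remains to find a point with no flat pair.

\section{Preliminary results}

The first lemma exploits (F2) and (F3). Commuting corners of skew-symmetric matrices also occur in~\cite{GL}, where they are treated by a dimension count.

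\begin{lem}\label{L:corners}
Let $q$ be a real $j_1\times m$ matrix, and suppose that $j_1-j_0>m(m-1)$. Assume that any $m$ rows of $q$ with indices greater than $j_0$ are linearly independent. Let $A$ and $B$ be matrices of the form $xq^T-qx^T$ such that $[A^{(j)},B^{(j)}]=0$ for $j_0\leq j\leq j_1$. Then:
\begin{enumerate}
\item[(i)] $A^{(j_0)}$ and $B^{(j_0)}$ are linearly dependent.
\item[(ii)] If $A^{(j_0)}=0$, then $B^{(j_0)}=(B\pi)^{(j_0)}$, where $\pi$ is the orthogonal projection onto $\ker A$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $A,B$ are not both zero, and put them simultaneously into block diagonal form. Grouping the blocks by ratio gives $A=\sum s_iC_i$ and $B=\sum t_iC_i$. Here the $C_i$ are nonzero skew-symmetric matrices with mutually orthogonal images, and the nonzero vectors $(s_i,t_i)$ are pairwise linearly independent. Every combination of $A$ and $B$ has rank at most $2m$, so there are at most $m$ indices $i$.

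Suppose that $j>j_0$ and that the $C_i^{(j)}$ have mutually orthogonal images. Let $c_i\in\R^{j-1}$ be the last column of $C_i^{(j)}$, without its final zero. Comparing the commutators at levels $j$ and $j-1$ gives $(\sum s_ic_i)\wedge(\sum t_ic_i)=0$. The $c_i$ are mutually orthogonal, so there is an index $i(j)$ with $c_i=0$ for all $i\neq i(j)$. Then $C_i^{(j-1)}C_{i'}^{(j-1)}=c_ic_{i'}^T=0$ for $i\neq i'$. By induction, the images are mutually orthogonal at every level down to $j_0$.

If $A^{(j_0)}=0$, it follows that $C_i^{(j_0)}=0$ whenever $s_i\neq0$. This proves (ii).

For (i), the pigeonhole principle gives a set $\Sigma$ of $m$ levels on which $i(j)$ takes a single value $i$. The entries of $t_iA-s_iB=xq^T-qx^T$ then vanish in the columns $\Sigma$ and the rows $\{1,\dots,j_0\}\cup\Sigma$. Let $x_\Sigma$ and $q_\Sigma$ be the square submatrices with rows $\Sigma$. The vanishing of the $\Sigma\times\Sigma$ block says that $S=q_\Sigma^{-1}x_\Sigma$ is symmetric. Replacing $x$ by $x-qS$ does not change $xq^T-qx^T$, so we may assume $x_\Sigma=0$. The other vanishing entries now show that the first $j_0$ rows of $x$ are zero. Thus $(t_iA-s_iB)^{(j_0)}=0$.
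\end{proof}

Inner products are extended complex-bilinearly in what follows.

\begin{lem}\label{L:pole}
Let $\Gamma(z)$ and $T(z)$ be square matrices that are holomorphic near $z_0$. Suppose that $\Gamma$ is symmetric, $\det\Gamma\not\equiv0$, and $\Gamma(z_0)$ has corank at most one. If $T\Gamma^{-1}$ is skew-symmetric, then it is holomorphic at $z_0$.
\end{lem}

\begin{proof}
After a holomorphic change of basis, $\Gamma$ is block diagonal, with a $1\times1$ block followed by a block that is invertible at $z_0$. All columns of $T\Gamma^{-1}$ other than the first are then holomorphic. By skew-symmetry, so is the first.
\end{proof}

Next we specify the points at which we will work. Consider the following condition on $p\in M$.
\begin{enumerate}
\item[(G1)] The truncations of $p_1^+,\dots,p_N^+,p_1^-,\dots,p_N^-$ to their first $2N$ coordinates form a basis of $\R^{2N}$.
\end{enumerate}
When it holds, let $u_1^+,\dots,u_N^+,u_1^-,\dots,u_N^-$ be the dual basis. Regard $u_a^\pm$ as a vector in $V_\pm$, and put $u_{\pm a}=\frac12(u_a^+\pm u_a^-)$. Then $\lb u_a,p_b\rb=\delta_{ab}$ for all $a,b\in\cA$. Let $E$ be the orthogonal complement of the $u_a$, so that $V=\spn\{p_a\mid a\in\cA\}\oplus E$.

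For $I\subset\{1,\dots,N\}$, write $\pm I=I\cup(-I)$. Given disjoint nonempty sets $I$ and $I'$, define the matrix $\rho$ by
$$\rho_{ad}=\frac{\lb p_a,p_d\rb}{z_d-z_a},\qquad a\in\pm I,\quad d\in\pm I'.$$
Given also a subspace $F\subset E$, let $W=\spn\{p_a\mid a\in\pm I\}\oplus F$. For $d\in\pm I'$, define $v_d(z)\in W\otimes\C$ by
\begin{equation}\label{E:vd}
\lb v_d(z),p_a\rb=(z-z_a)\rho_{ad}\quad(a\in\pm I),\qquad v_d(z)-p_d\perp F.
\end{equation}
Let $\Gamma(z)$ be the Gram matrix of the vectors $v_d(z)$. It is a polynomial of degree two in $z$. If the columns of $\rho$ are independent, its leading coefficient is invertible.

\begin{definition}
The point $p$ is \emph{good} if it satisfies (G1) and the following conditions.
\begin{enumerate}
\item[(G2)] In the matrix with columns $p_1^+,\dots,p_N^+$, any $N$ rows with indices greater than $l$ are independent. In the matrix whose $2N$ columns are the first $l$ coordinates of the $p_a^+$ and $p_a^-$, any $2N$ rows with indices greater than $2N$ are independent.
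\item[(G3)] For all $I,I'$, the matrix $\rho$ has maximal rank.
\item[(G4)] For all $I,I'$ with $|I'|\leq|I|$, all $F$, and all $z\in\C$, the matrix $\Gamma(z)$ has corank at most one.
\end{enumerate}
\end{definition}

\begin{lem}\label{L:good}
Let $p^\infty\in M$ be a point whose components form a basis of $\R^N\subset V_+$. There is a sequence of good points converging to $p^\infty$, along which $u_1^+,\dots,u_N^+$ converge to the basis of $\R^N$ dual to $p^\infty$.
\end{lem}

\begin{proof}
Call $p$ \emph{special} if the $p_a^+$ form a basis of $\spn\{e_1,\dots,e_N\}\subset V_+$ and the $p_a^-$ form a basis of $\spn\{e_{N+1},\dots,e_{2N}\}\subset V_-$. At a special point, (G1) holds, the $u_a^+$ are the basis of $\R^N$ dual to the $p_a^+$, and $E$ is orthogonal to all the $p_a$. Hence, for every $F$,
$$\Gamma(z)=\rho^T(z-Z)(P^TP)^{-1}(z-Z)\rho,$$
where $P$ has columns $p_a$ and $Z=\operatorname{diag}(z_a)$, with $a\in\pm I$.

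So at special points, (G3) and (G4) depend only on the Gram matrices $G^\pm$ of the $p_a^\pm$, and they are unaffected by rescaling the $p_a$. For each pair $I,I'$, they define a Zariski open set of pairs $(G^+,G^-)$; for (G4), take resultants of $\det\Gamma$ and the minors of $\Gamma$. This set is nonempty. Indeed, match the smaller of $I,I'$ injectively with the larger, let $\Theta$ be the symmetric adjacency matrix of the matching, and take $G^+=G^-=\frac12(1+\frac12\Theta)$. Then $P^TP=1$, and $\rho$ has exactly one nonzero entry for each matched pair and its negative. If $|I'|\leq|I|$, then $\Gamma(z)$ is diagonal, and its diagonal entries vanish at distinct points. Thus there are special points satisfying (G3) and (G4) arbitrarily close to $p^\infty$.

Together, (G1), (G3) and (G4) define an open subset of $M$. For (G4), this is because $F$ ranges over a compact union of Grassmannians and the zeros of $\det\Gamma$ are locally bounded. Condition (G2) holds on a dense set. Sufficiently small perturbations of the special points therefore give the required sequence.
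\end{proof}

\section{A point of positive curvature}

For a point satisfying (G1) and for $X\in\mm_p$, define skew-symmetric $N\times N$ matrices
$$\sigma^\pm(X)_{ab}=\lb u_a^\pm,x_b^\pm\rb-\lb u_b^\pm,x_a^\pm\rb.$$
These are the compressions of $\alpha_X$ to the $u_a^+$ and of $\delta_X$ to the $u_a^-$. They are also the compressions of $\alpha_X^{(2N)}+\delta_X^{(2N)}$ to the $u_a^+$ and to the $u_a^-$.

We will show that, at good points near $p^\infty$, the map $\sigma^+$ is small on the span of any flat pair. We then rule out the limiting pair. Moving off a degenerate point in this way is in the spirit of~\cite{T1,KT}.

Fix a flat pair at a good point $p$. By (F3), (G2), \eqref{E:dims} and Lemma~\ref{L:corners}(i), we may choose its basis $X,Y$ so that $\sigma^+(X)=\sigma^-(X)=0$. Let $I=\{a>0\mid X_a\neq0\}$, and take $x_a=0$ for $a\notin\pm I$. Then $\lb u_a,x_b\rb$ is symmetric in $a,b\in\cA$, so it vanishes unless $a,b\in\pm I$.

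Let $P$ and $x$ be the matrices with columns $p_a$ and $x_a$, $a\in\pm I$. We have shown that $x=PS+\xi$, where $S$ is symmetric and the columns of $\xi$ lie in $E$. Put $Z=\operatorname{diag}(z_a)_{a\in\pm I}$, $R=(z-Z)^{-1}$ and $\Omega=SZ-ZS$. Since $L_X=xRP^T-PRx^T$, we obtain
\begin{equation}\label{E:LX}
L_X(z)=PR\Omega RP^T+\xi RP^T-PR\xi^T.
\end{equation}
Let $F=\im\xi$ and $W=\im P\oplus F$. Define
$$\cH=\{h\in\R^{\pm I}\mid\xi h=0,\ \Omega h\in\im\xi^T\}.$$
For $h\in\cH$, let $v_h(z)$ be the unique vector of $W$ with
$$P^Tv_h(z)=(z-Z)h,\qquad\xi^Tv_h(z)=\Omega h.$$
This is a polynomial of degree one in $z$. Its leading coefficient $\dot v_h$ satisfies $P^T\dot v_h=h$ and $\xi^T\dot v_h=0$. We complexify these spaces when $z$ is not real.

\begin{lem}\label{L:kernel}
If $z$ is not a pole of $L_X$, then $\ker L_X(z)=W^\perp\oplus\{v_h(z)\mid h\in\cH\}$. The map $h\mapsto v_h(z)$ is injective for every $z\in\C$, and so is the map $h\mapsto\dot v_h$.
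\end{lem}

\begin{proof}
If $h=RP^Tv$, then $L_X(z)v=PR(\Omega h-\xi^Tv)+\xi h$. The two summands lie in complementary subspaces, which gives the first claim. Suppose that $v_h(z)=0$ with $h\neq0$. Then $z=z_a$ and $h$ is a multiple of $e_a$ for some $a\in\pm I$, and $\Omega e_a=0$, $\xi e_a=0$. This makes $x_a$ a multiple of $p_a$, contrary to $X_a\neq0$. The last claim is clear.
\end{proof}

Let $s(z)$ be either some $v_h(z)$ or a constant vector in $W^\perp$. By (F1), $L_Ys$ takes values in $\ker L_X$, so
\begin{equation}\label{E:section}
L_Y(z)s(z)=v_{\eta(z)}(z)+\tau(z)
\end{equation}
for rational functions $\eta(z)\in\cH$ and $\tau(z)\in W^\perp$. By the injectivity in Lemma~\ref{L:kernel}, the finite poles of $\eta$ and $\tau$ are no worse than those of $L_Ys$, and $\eta=O(|L_Ys|/|z|)$ at infinity. In particular, $\eta$ vanishes at infinity. Moreover, $L_Ys$ has no pole at $z_a$ for $a\in\pm I$. Indeed, $Y_a$ is a multiple of $X_a$, and $X_as(z_a)$ is a residue of $L_Xs=0$.

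\begin{lem}\label{L:support}
If $d\notin\pm I$, then $Y_d=0$.
\end{lem}

\begin{proof}
Suppose that $I'=\{d>0\mid d\notin I,\ Y_d\neq0\}$ is nonempty. In this proof $d$ ranges over $\pm I'$, and $Y_d=y_d\wedge p_d$.

\emph{Step 1: $|I'|<|I|$.} The residue of (F1) at $z_d$ shows that $L_X(z_d)$ commutes with $Y_d$, so it preserves the plane $\spn\{p_d,y_d\}$. A skew-symmetric map of a plane is either invertible or zero. The image of $L_X$ lies in $W$, and $p_d\notin W$ because $u_d\in W^\perp$. Hence $L_X(z_d)$ annihilates $p_d$ and $y_d$. By Lemma~\ref{L:kernel}, there are $\rho_d,\rho_d'\in\cH$ with
$$p_d\in v_{\rho_d}(z_d)+W^\perp,\qquad y_d\in v_{\rho_d'}(z_d)+W^\perp.$$
Here $\rho_d=R(z_d)P^Tp_d$ is the $d$th column of $\rho$. Since $\xi^Tv_{\rho_d}(z)$ is constant, it equals $\xi^Tp_d$, so $v_{\rho_d}$ is the function $v_d$ of~\eqref{E:vd}. If $|I'|\geq|I|$, then (G3) gives $\cH=\R^{\pm I}$. This forces $\xi=0$ and $\Omega=0$, and so $X=0$. Thus $|I'|<|I|$, and the $\rho_d$ are independent.

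\emph{Step 2: $L_Y(z)$ preserves $\cK(z)=W^\perp\oplus\spn\{v_d(z)\}$.} Comparing residues in~\eqref{E:section} gives
$$\eta(z)=\sum_d\frac{\lb p_d,s(z_d)\rb\rho_d'-\lb y_d,s(z_d)\rb\rho_d}{z-z_d}.$$
Take $s=u_e$ with $e\in\pm I'$. Then $L_Ys=O(z^{-1})$, so $\eta=O(z^{-2})$ and the residues of $\eta$ add up to zero. This says that $\rho_e'=\sum_d\lb y_d,u_e\rb\rho_d$. Consequently $\eta(z)\in\spn\{\rho_d\}$ for every $s$, which proves the invariance. It also shows that $p_d,y_d\in\cK(z_d)$.

\emph{Step 3: the restriction of $L_Y$ to $\cK$.} Let $v(z)$ be the matrix with columns $v_d(z)$, so that $\Gamma=v^Tv$. Let $\Pi_0$ be the orthogonal projection onto $W^\perp$, and put
$$\Pi=\Pi_0+v\Gamma^{-1}v^T,\qquad\Lambda=L_Y\Pi.$$
For real $z$, the matrix $\Gamma(z)$ is positive definite and $\Pi(z)$ is the orthogonal projection onto $\cK(z)$. Hence the rational function $\Lambda$ is skew-symmetric and vanishes at infinity. We claim that
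\begin{equation}\label{E:Lambda}
\Lambda(z)=\sum_d\frac{Y_d}{z-z_d}.
\end{equation}

By Step 2, $L_Yv=vT+\tau$, where the columns of $\tau$ lie in $W^\perp$. The functions $T$, $\tau$ and $L_Y\Pi_0$ have poles only at the $z_d$. So any other pole of $\Lambda$ is a zero $z_0$ of $\det\Gamma$, which is not real. At $z_0$, the function $\Lambda\Pi_0=L_Y\Pi_0$ is holomorphic, and by skew-symmetry so is $\Pi_0\Lambda$. The remaining block is
$$(1-\Pi_0)\Lambda(1-\Pi_0)=vT\Gamma^{-1}v^T.$$
Since $v(z)$ is injective, $T\Gamma^{-1}$ is skew-symmetric. It is holomorphic at $z_0$ by (G4) and Lemma~\ref{L:pole}. Finally, the pole of $\Lambda$ at $z_d$ is simple, with residue $Y_d\Pi(z_d)=Y_d$. This proves~\eqref{E:Lambda}.

\emph{Step 4: a contradiction.} For $a\in\pm I$, the vector $p_a$ is orthogonal to $\cK(z_a)$ by~\eqref{E:vd}. Since $\Lambda=\Lambda\Pi$, we get $\Lambda(z_a)p_a=0$.

Let $P'$ and $y$ have columns $p_d$ and $y_d$, and put $Z'=\operatorname{diag}(z_d)$ and $R'=(z-Z')^{-1}$. The vectors $r_a=R'(z_a)P'^Tp_a$ are the rows of $-\rho$, so they span $\R^{\pm I'}$. By~\eqref{E:Lambda}, the equation $\Lambda(z_a)p_a=0$ reads $yr_a=P'R'(z_a)y^Tp_a$. Hence $y=P'A$ for some matrix $A$, and
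$$\Lambda=P'R'(z\Xi_1-\Xi_0)R'P'^T,\qquad\Xi_1=A-A^T,\quad\Xi_0=Z'A-A^TZ'.$$
It follows that $(z_a\Xi_1-\Xi_0)r_a=0$ for all $a\in\pm I$. As $\Xi_0$ and $\Xi_1$ are skew-symmetric, this gives $(z_a-z_b)r_b^T\Xi_1r_a=0$. So $r_b^T\Xi_1r_a=0$ for all $a,b$, the case $a=b$ being trivial. Therefore $\Xi_1=0$, then $\Xi_0=0$, and $\Lambda=0$. This contradicts~\eqref{E:Lambda}.
\end{proof}

The next lemma is the reason for introducing the reflection $J$. Norms of matrices are operator norms.

\begin{lem}\label{L:transfer}
Let $\pi$ be the orthogonal projection of $V_+$ onto $\ker\alpha_X$. Then $\|\alpha_Y\pi\|\leq\|\delta_Y\|$.
\end{lem}

\begin{proof}
Expand $L_X=A_0z^{-1}+A_1z^{-2}+\cdots$ and $L_Y=B_0z^{-1}+B_1z^{-2}+\cdots$. Then $A_0=2(\alpha_X\oplus\delta_X)$ and $B_0=2(\alpha_Y\oplus\delta_Y)$, while $A_1=\sum z_aX_a$ interchanges $V_+$ and $V_-$. By~\eqref{E:LX},
$$A_0=\xi P^T-P\xi^T,\qquad A_1=P\Omega P^T+\xi ZP^T-PZ\xi^T.$$

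We first show that
\begin{equation}\label{E:imp}
A_0v=0\ \text{ and }\ A_1v\in\im A_0\quad\Longrightarrow\quad B_0v=0.
\end{equation}
Put $h=P^Tv$. The first hypothesis gives $\xi h=0$ and $\xi^Tv=0$. Then $A_1v=P\Omega h+\xi Zh$, and the second hypothesis gives $\Omega h\in\im\xi^T$. Thus $h\in\cH$ and $v\in\dot v_h+W^\perp$. By Lemma~\ref{L:support}, the image of $L_Y$ lies in $W$, so $B_0$ annihilates $W^\perp$. By the same lemma, $L_Yv_h$ has no finite poles, so $\eta=0$ in~\eqref{E:section}. Hence $L_Yv_h\in W\cap W^\perp=0$, and letting $z\to\infty$ gives $B_0\dot v_h=0$. This proves~\eqref{E:imp}.

The two leading terms of (F1) are $[A_0,B_0]=0$ and $[A_0,B_1]+[A_1,B_0]=0$. Let $\pi_0$ be the orthogonal projection onto $\ker A_0$. It commutes with $J$ and $B_0$, and the second equation shows that $\pi_0A_1\pi_0$ commutes with $B_0$. Let $v\in(\ker\alpha_X)\otimes\C$ be an eigenvector of $B_0$ with nonzero eigenvalue. By~\eqref{E:imp}, the vector $\pi_0A_1v\in V_-\otimes\C$ is nonzero, and it is an eigenvector of $B_0$ with the same eigenvalue. So every nonzero eigenvalue of the skew-symmetric matrix $\alpha_Y\pi$ is an eigenvalue of $\delta_Y$.
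\end{proof}

\begin{prop}\label{P:small}
Every $Y$ in the span of a flat pair at a good point satisfies
$$|\sigma^+(Y)_{ab}|\leq|u_a^+|\,|u_b^+|\,\|\delta_Y\|.$$
\end{prop}

\begin{proof}
Let $X$ be as above; we may assume that $Y$ is independent of $X$. By (F2), (G2), \eqref{E:dims} and Lemma~\ref{L:corners}(i), the span contains some $X'\neq0$ with $\alpha_{X'}^{(l)}=0$. In particular $\sigma^+(X')=0$. If $X'$ is independent of $X$, then $\sigma^+$ vanishes on the whole span. Otherwise $\alpha_X^{(l)}=0$, and Lemma~\ref{L:corners}(ii) gives $\alpha_Y^{(l)}=(\alpha_Y\pi)^{(l)}$. Now apply Lemma~\ref{L:transfer}.
\end{proof}

We turn to the limit point. Choose $p^\infty\in M$ so that its components form a basis of $\R^N\subset V_+$ and so that:
\begin{enumerate}
\item[($*$)] for all disjoint nonempty $I,I'\subset\{1,\dots,N\}$ of equal size, the matrix $\big(\lb p_a^\infty,p_b^\infty\rb/(z_a^2-z_b^2)\big)_{a\in I,\,b\in I'}$ is invertible.
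\end{enumerate}
This holds for a generic choice, since each determinant is a nonzero polynomial in the off-diagonal entries of the Gram matrix. At $p^\infty$, define $\sigma^+$ using the basis $u_a^+$ of $\R^N$ dual to $p^\infty$.

\begin{lem}\label{L:limit}
If $X,Y\in\mm_{p^\infty}$ satisfy \textup{(F1)} and $\sigma^+(X)=\sigma^+(Y)=0$, then $X$ and $Y$ are linearly dependent.
\end{lem}

\begin{proof}
Suppose not. Let $I$ be the set of $a>0$ for which $X_a$ or $Y_a$ is nonzero. After a change of basis, $X_a\neq0$ and $Y_a=\varphi_aX_a$ for all $a\in I$. The matrix $\varphi=\operatorname{diag}(\varphi_a)$ is not scalar. In this proof, all matrices have columns indexed by $I$ rather than $\pm I$. Let $P$, $x^\pm$ have columns $p_a^\infty$, $x_a^\pm$, and let $Z=\operatorname{diag}(z_a)$.

Since $\sigma^+(X)=0$, we have $x^+=PS+\xi_+$, where $S$ is symmetric and $P^T\xi_+=0$. Since $\sigma^+(Y)=0$, the matrix $S\varphi$ is symmetric too, so $S$ commutes with $\varphi$. Put
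$$w=z^2,\quad R=(w-Z^2)^{-1},\quad\Omega=SZ^2-Z^2S,\quad\xi_-=x^-Z,\quad\xi=\xi_++z^{-1}\xi_-.$$
Because $p_{-a}^\infty=p_a^\infty$, we can combine the poles at $\pm z_a$ to get
$$\frac{L_X(z)}{2z}=PR\Omega RP^T+\xi RP^T-PR\xi^T.$$
The formula for $L_Y$ is the same, with $\Omega\varphi$ and $\xi\varphi$ in place of $\Omega$ and $\xi$. Let $H=RP^TPR$. Using $P^T\xi=0$ and $[\Omega,\varphi]=0$, the blocks of (F1) become
\begin{equation}\label{E:blocks}
\xi[H,\varphi]\xi^T=0,\qquad\xi[H,\varphi]\Omega=0,\qquad\Omega[H,\varphi]\Omega=[\xi^T\xi,\varphi].
\end{equation}

In the last equation, the left side is a rational function of $w$ that is regular at $0$ and vanishes at infinity. On the right side, $\xi^T\xi=\xi_+^T\xi_++w^{-1}\xi_-^T\xi_-$. So both sides vanish, and $\varphi$ commutes with $\xi_+^T\xi_+$ and $\xi_-^T\xi_-$. The subspace
$$\cS=\im\Omega+\im\xi_+^T+\im\xi_-^T\subset\R^I$$
is therefore invariant under $\varphi$. Since $\xi_\pm$ take values in $V_\pm$, we have $\im\xi^T=\im\xi_+^T+\im\xi_-^T$. Thus~\eqref{E:blocks} says that $s^T[H,\varphi]s'=0$ for all $s,s'\in\cS$.

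No coordinate vanishes identically on $\cS$, because $X_a\neq0$ for all $a\in I$. Hence $\cS$ meets every eigenspace of $\varphi$ nontrivially. Choose nonzero $s,s'\in\cS$ in different eigenspaces. Their supports are disjoint, and we may assume that the support of $s$ is at least as large as that of $s'$. We have
$$0\equiv s^THs'=\sum_{a,b}\frac{s_a\lb p_a^\infty,p_b^\infty\rb s_b'}{(w-z_a^2)(w-z_b^2)}.$$
Taking residues gives $\sum_b\lb p_a^\infty,p_b^\infty\rb s_b'/(z_a^2-z_b^2)=0$ for every $a$ in the support of $s$. This contradicts ($*$).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Section 3, it suffices to find a point with no flat pair. Let $p^i\to p^\infty$ be the sequence of good points from Lemma~\ref{L:good}, and suppose that each $p^i$ has a flat pair $X^i,Y^i$. We may take these pairs to be $Q$-orthonormal. A subsequence converges to an orthonormal pair $X,Y\in\mm_{p^\infty}$ that satisfies (F1).

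The components of $p^i$ in $V_-$ tend to zero, so $\delta_{X^i}$ and $\delta_{Y^i}$ tend to zero. The vectors $u_a^+$ converge to the basis dual to $p^\infty$. Proposition~\ref{P:small} now gives $\sigma^+(X)=\sigma^+(Y)=0$, which contradicts Lemma~\ref{L:limit}. Hence some $p^i$ has no flat pair, and every plane at that point has positive curvature.
\end{proof}

\end{document}
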